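\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Non-minimal Yang--Mills connections on the four-sphere\\ with no continuous symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We construct smooth $SU(2)$ Yang--Mills connections on the round four-sphere which are not instantons and which are fixed, up to gauge, by only finitely many conformal transformations. There are infinitely many of them on each bundle whose second Chern number is different from $\pm1,\pm2,\pm4$. Their curvature concentrates along a link of Hopf circles, half of which carry a self-dual monopole and half an anti-self-dual one.}

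\section{Introduction and statement of the results}

Let $P$ be a principal $SU(2)$-bundle over the round sphere $S^4$, and identify $\mathfrak{su}(2)$ with $\R^3$ so that the bracket is the cross product. We study the Yang--Mills energy
\[
\YM(A)=\int_{S^4}|F_A|^2\,dv
\]
of a connection $A$ on $P$, and its Euler--Lagrange equation
\begin{equation}\label{YM}
d_A^*F_A=0 .
\end{equation}
One has $\YM(A)\geq16\pi^2|c_2(P)|$, with equality exactly for instantons, that is for self-dual or anti-self-dual connections. All other solutions of \eqref{YM} are called non-minimal. The energy is conformally invariant, and we set
\[
\Sym(A)=\{g\in\operatorname{Conf}(S^4):\ g^*A\text{ is gauge equivalent to }A\}.
\]

Non-minimal solutions are unstable \cite{BL}, and bubbling makes them hard to find by minimax methods. The first ones were obtained by Sibner, Sibner and Uhlenbeck \cite{SSU} on the trivial bundle. They imposed invariance under a circle action and adapted the work of Taubes \cite{T1} on monopole--antimonopole pairs. Sadun and Segert \cite{SS} found solutions for every $c_2\neq\pm1$ among the connections invariant under the irreducible action of $SO(3)$; see also Bor \cite{Bor}. In these works a continuous group lowers the dimension of the problem and restores compactness. As far as we know, $\Sym(A)$ contains a circle for every non-minimal $SU(2)$ solution on the round sphere in the literature. This leaves open whether continuous symmetry is a feature of the equation or only of the methods.

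We show that it is a feature of the methods. Write $S^4=\C^2\cup\{\infty\}$ and let
\[
y(x)=(2x_1\bar x_2,\,|x_1|^2-|x_2|^2)\in\C\times\R=\R^3
\]
be the Hopf map. For an integer $k\geq3$ and $0<s<1$, let $\Lambda_+$ be the family of the $k$ fibres of $y$ over the points $(e^{2\pi ih/k},0)$, $h\in\Z$. Let $\Lambda_-$ be the family of the $k$ fibres over the points $(se^{\pi i(2h+1)/k},0)$. Together they form a link $\Lambda(s)$ of $2k$ round circles. Our first result is the following.

\begin{theorem}\label{thm1}
Let $k\geq3$ and $j$ be integers, with $j$ even if $k$ is even. There is $s_k\in(0,1)$ with the following property. For every large integer $\ell$, even if $k$ is even, the bundle with $c_2=kj$ carries a smooth, irreducible, non-minimal solution $B_\ell$ of \eqref{YM}, and as $\ell\to\infty$
\begin{itemize}
\item[i)] $\YM(B_\ell)=32\pi^2k\ell+O(1)$;
\item[ii)] $\ell^{-1}|F_{B_\ell}|^2dv$ converges weakly to the measure which is uniformly distributed, with mass $16\pi^2$, on each circle of $\Lambda(s_k)$.
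\end{itemize}
\end{theorem}

The proof occupies Section 3. We start from an abelian solution with Dirac singularities along $\Lambda(s)$, and we fill in each circle with a hyperbolic monopole \cite{At} of mass about $\ell$. The forces between the two families cancel when $s$ is a critical point of an elementary electrostatic potential. Either family alone would give a connection invariant under the Hopf action $x\mapsto e^{it}x$. However, the two families require different lifts of this action to the bundle, and these lifts agree only on a cyclic subgroup of order about $2\ell$. The finite group that survives is still large enough to remove all but two of the almost null directions of the second variation. In Section 4 we prove that the circle is lost for the exact solution too.

\begin{theorem}\label{thm2}
The group $\Sym(B_\ell)$ is finite for all large $\ell$. Consequently, every $SU(2)$-bundle over the round $S^4$ with $c_2\notin\{\pm1,\pm2,\pm4\}$ carries non-minimal Yang--Mills connections of arbitrarily large energy with no continuous symmetry.
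\end{theorem}

In particular, the conformal orbits of these solutions in the space of gauge classes have the largest possible dimension, $15$.

Several of the ideas that we use come from elsewhere. Monopoles twisted along a circle, which differ by the lift of the circle action, are the constituents of periodic instantons found in \cite{LY,KvB}. Foscolo and Ross \cite{FR} glued such constituents into an abelian background, within the first order self-duality equation. Here the two families have opposite duality, so we must solve the second order equation and balance the forces. Wang \cite{W} obtained non-minimal solutions on $S^2\times S^2$ and $S^1\times S^3$ by gluing instantons and anti-instantons. For the Yamabe equation there is a parallel passage from the solutions of Ding \cite{D}, which are invariant under large continuous groups, to constructions which rely on rotations of large finite order \cite{dPMPP,MMW}.

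\section{Definitions and notation}

We work with the adjoint bundle $E$, an oriented Euclidean bundle of rank three. Every such bundle over $S^4$ comes from a unique $SU(2)$-bundle, with the same gauge classes of connections. Locally $\nabla_A\xi=d\xi+A\times\xi$, and
\[
c_2=-\frac1{16\pi^2}\int_{S^4}\la F_A\wedge F_A\ra .
\]
We write $(\cdot,\cdot)$ for the $L^2$ product, $\|\cdot\|_p$ for the $L^p$ norm, and
\[
\|\xi\|^2=\|\nabla_A\xi\|_2^2+\|\xi\|_2^2 .
\]
For $\alpha\in\Omega^1(E)$ we have $F_{A+\alpha}=F_A+d_A\alpha+\alpha\wedge\alpha$, where $(\alpha\wedge\alpha)_{\mu\nu}=\alpha_\mu\times\alpha_\nu$. By the Weitzenb\"ock formula, the quadratic part of $\YM(A+\alpha)+\|d_A^*\alpha\|_2^2$ is
\begin{equation}\label{Q}
Q(\alpha)=\int_{S^4}\big(|\nabla_A\alpha|^2+3|\alpha|^2+q(\alpha)\big)dv,\qquad
q(\alpha)=4\sum_{\mu<\nu}F_{\mu\nu}\cdot(\alpha_\mu\times\alpha_\nu).
\end{equation}

Let $T$ and $D$ be the vector fields on $S^4$ which generate $x\mapsto e^{it}x$ and $x\mapsto e^tx$. If the flow of $T$ is lifted to $E$, the derivative of sections along the lift has the form $\mathcal L=\nabla_T-\Psi\times$ for a section $\Psi$ of $E$. We call $\Psi$ the Higgs field of the lift. The lift preserves $A$ if and only if
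\begin{equation}\label{higgs}
d_A\Psi=-i_TF_A .
\end{equation}

Consider a fibre $\gamma=y^{-1}(p)$ with $|p|=R^2>0$. Choose unitary coordinates $(z,w)$ in which $\gamma=\{|z|=R,\ w=0\}$. Then $|y-p|^2=(|x|^2+R^2)^2-4R^2|z|^2$. Define $\theta$, $\rho_\gamma$ and a unit vector $\sigma\in\R^3$ by
\[
\theta=\arg z,\qquad \coth\rho_\gamma=\frac{|x|^2+R^2}{|y-p|},\qquad \sigma=\frac{(2Rw,\,|x|^2-R^2)}{|y-p|}.
\]
With $\rho=\rho_\gamma$ we have $|z|^{-2}|dx|^2=d\theta^2+d\rho^2+\sinh^2\!\rho\,|d\sigma|^2$. This is the product metric of $S^1\times\mathbb H^3$, and $\gamma=\{\rho=0\}$. Moreover $T\theta=1$, $T\rho=0$ and $T\sigma=e_3\times\sigma$.

For a real number $m>1$ and a sign $\e=\pm1$, we use the explicit monopole of \cite{Ch,N}:
\[
A_\gamma=(W-1)\,\sigma\times d\sigma+\e\phi\,\sigma\,d\theta,\qquad
W=\frac{m\sinh\rho}{\sinh m\rho},\qquad \phi=m\coth m\rho-\coth\rho .
\]
It is a smooth connection on the trivial bundle over $S^1\times\mathbb H^3$. If $\omega$ is the pull-back by $\sigma$ of the area form of $S^2$, then
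\begin{equation}\label{curv}
F_{A_\gamma}=(W^2-1)\,\sigma\,\omega+dW\wedge(\sigma\times d\sigma)+\e\,(\sigma\,d\phi+\phi W\,d\sigma)\wedge d\theta .
\end{equation}
The identities $W'=-\phi W$ and $\phi'\sinh^2\rho=1-W^2$ show that this curvature is self-dual for one value of $\e$ and anti-self-dual for the other. We orient $S^4$ so that $\e=+1$ is the self-dual case. This choice is the same for all fibres, and it only affects the sign of $j$ in Theorem \ref{thm1}. The same identities give
\begin{equation}\label{tubeenergy}
\int_{\{\rho<t\}}|F_{A_\gamma}|^2dv=16\pi^2\phi(t)\big(1-W(t)^2\big).
\end{equation}

Replacing $W$ by $0$ and $\phi$ by $\phi_\infty=m-\coth\rho$ gives a connection for which $\sigma$ is parallel. Its curvature is $f_\gamma\,\sigma$, where
\[
f_\gamma=-\omega-\e\,d\big((\coth\rho-1)\,d\theta\big).
\]
The form $f_\gamma$ is smooth on all of $S^4\setminus\gamma$. Indeed $\coth\rho-1$ is a smooth multiple of $|z|^2$ near $\{z=0\}$, and the point $\infty$ is treated by inversion. It is closed and has the same duality as $F_{A_\gamma}$. Since $i_T\omega=d\sigma_3$, we have
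\begin{equation}\label{u}
i_Tf_\gamma=du_\gamma,\qquad
u_\gamma=\e\coth\rho-\sigma_3=
\begin{cases}
\ \ 2|p|/|y-p| & \text{if }\e=+1,\\
-2|y|/|y-p| & \text{if }\e=-1.
\end{cases}
\end{equation}

From now on the circles of $\Lambda_\pm$ carry the sign $\e=\pm1$. We put
\[
f_\pm=\sum_{\gamma\in\Lambda_\pm}f_\gamma,\qquad f=f_++f_-,\qquad u=\sum_\gamma u_\gamma,\qquad
V(s)=\sum_{h=0}^{k-1}\frac1{|1-se^{\pi i(2h+1)/k}|}.
\]
Since $k\geq3$, we have $V(s)=k+\frac k4s^2+O(s^3)$ near $0$. The identity $V(1/s)=sV(s)$ gives $V'(1)=-V(1)/2<0$. Hence the maximum of $V$ on $[0,1]$ is attained at an interior point $s_k$. By analyticity there is an interval $J=[s',s'']\subset(0,1)$ in which $s_k$ is the only critical point, and such that
\begin{equation}\label{sign}
V'(s')>0>V'(s'').
\end{equation}

We fix numbers $s''<t_1<t_2<1$. We then fix $r>0$ so small that, for all $s\in J$, the tubes $U_\gamma=\{\rho_\gamma<3r\}$ are disjoint and do not meet the shell $\{t_1\leq|x|^2\leq t_2\}$. We set
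\[
\rho=\min\{3r,\min_\gamma\rho_\gamma\},\qquad M=S^4\setminus\Lambda(s),\qquad M_0=\{\rho\geq2r\}.
\]
The function $\rho$ is comparable to the distance from the link, which has codimension three. Thus the inequalities of Kato, Sobolev and Hardy give
\begin{equation}\label{hardy}
\|\xi\|_4+\|\xi/\rho\|_2\leq C\|\xi\|
\end{equation}
for $E$-valued forms, with $C$ independent of the connection. Finally, $\eta$ is a fixed smooth non-increasing function with $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Throughout, $\ell$ is large, and constants are independent of $\ell$ and of $s\in J$.

\section{Construction of the solutions}

Let $\ell_+=\ell$, $\ell_-=\ell+j$ and $n=\ell_++\ell_-$. To the circles $\gamma\in\Lambda_\e$ we assign the parameter
\begin{equation}\label{mass}
m=m_\e=\ell_\e-\e\sum_{\gamma'\neq\gamma}u_{\gamma'}|_\gamma
=\ell_\e+2V(s)-\sum_{h=1}^{k-1}\frac2{|1-e^{2\pi ih/k}|}.
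\end{equation}
The form $f-f_\gamma$ is smooth and closed on $U_\gamma$. Let $b_\gamma$ be its primitive obtained by radial integration from $\gamma$. It is $T$-invariant and $|b_\gamma|\leq C\rho$. On the trivial bundle over $U_\gamma$ we define
\begin{equation}\label{A}
\begin{split}
A={}&\big(\eta(\rho/r)W-1\big)\,\sigma\times d\sigma
+\e\big(\phi_\infty+\eta(\rho/r)(\phi-\phi_\infty)\big)\sigma\,d\theta\\
&+\big(1-\eta(m\rho)\big)\,b_\gamma\,\sigma .
\end{split}
\end{equation}
For $\rho\geq2r$ this coincides with
\[
a_\gamma=-\sigma\times d\sigma+(\e\phi_\infty\,d\theta+b_\gamma)\,\sigma .
\]
The connection $a_\gamma$ is defined on $U_\gamma\setminus\gamma$ and has curvature $f\sigma$. It preserves $\sigma$ and the line bundle $L_\gamma=\sigma^\perp$, whose complex structure is $\sigma\times$.

We lift the Hopf action to $U_\gamma\times\R^3$ by rotations about $e_3$. This lift preserves $A$ and $a_\gamma$. Its Higgs field for $A$ is $e_3+A(T)$. For $a_\gamma$ it is
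\begin{equation}\label{localhiggs}
e_3+a_\gamma(T)=\big(\e m-u_\gamma+b_\gamma(T)\big)\sigma=(\e\ell_\e-u)\,\sigma .
\end{equation}
The last equality follows from \eqref{mass}, because $b_\gamma(T)$ vanishes on $\gamma$ and has differential $-d(u-u_\gamma)$.

Let $G_0\subset U(2)$ be the preimage of the dihedral group $D_k\subset SO(3)$ which preserves the two polygons under the link. The group $D_k$ contains the half-turn about each vertex of either polygon. We shall also use the antiunitary involution $\kappa(x_1,x_2)=(\bar x_2,\bar x_1)$, which maps each circle of the link to itself.

\begin{lemma}\label{glue}
The connections \eqref{A} extend to a connection $A$ on a bundle $E$ over $S^4$ with the following properties.
\begin{itemize}
\item[i)] Over $M$ there are a splitting $E=\R\sigma\oplus L$ and a connection $a$ which preserves it and has curvature $f\sigma$. Moreover $a=a_\gamma$ on $U_\gamma\setminus\gamma$, and $A=a$ on $M_0$.
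\item[ii)] A finite group $G=G_1\cup\kappa G_1$ acts on $E$ and preserves $A$. Here $G_1\subset G_0$ maps onto $D_k$ and contains the scalar $e^{2\pi i/n}$.
\item[iii)] For fixed $\ell$, we may regard $A$ as a smooth family of connections, indexed by $s\in J$, on a fixed $G$-bundle.
\end{itemize}
\end{lemma}

\begin{proof}
The manifold $M$ is simply connected. Its second homology is generated by the spheres linking the circles, and on these $f$ has integral $\pm4\pi$. So there is a Hermitian line bundle with connection $(L,a)$ over $M$ whose curvature is $if$. It is unique up to isomorphism, and its automorphisms are the constant phases. We use the same letter $a$ for the induced connection on $\R\sigma\oplus L$.

The group $G_0$ preserves $f$ and fixes $0$. It therefore acts on $(L,a)$, if we require each lift to be the identity on the fibre over $0$. By \eqref{higgs} and \eqref{u}, the Higgs field of the Hopf action for this lift is $(2k-u)\sigma$. Since $\kappa^*f=-f$, the map $\kappa$ lifts to an antilinear involution of $(L,a)$. Looking at the fibre over $0$, we see that these lifts define an action of $G_0\cup\kappa G_0$.

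Let $\Pi_\gamma$ be the set of unitary isomorphisms $(L_\gamma,a_\gamma)\to(L,a)$ over $U_\gamma\setminus\gamma$. The bundle $L_\gamma^{-1}\otimes L$ is flat, and a Hopf orbit generates the fundamental group of $U_\gamma\setminus\gamma$. By \eqref{localhiggs} the two Higgs fields differ by the integer $2k-\e\ell_\e$, so the holonomy along this orbit is trivial. Thus $\Pi_\gamma$ is a circle, on which the phases act simply transitively. Any choice of elements $\pi_\gamma\in\Pi_\gamma$ glues the bundles $U_\gamma\times\R^3$ to $\R\sigma\oplus L$ and gives i). We must make this choice symmetric.

For $g\in G_0\cup\kappa G_0$ we have $\sigma_{g\gamma}\circ g=O\sigma_\gamma$ for a constant $O\in O(3)$, with $\det O=1$ exactly when $g\in G_0$. Pull-back by $g$ multiplies the forms $d\theta$, $f$ and $b$ by $\det O$. Hence the rotation $(\det O)O$ identifies the local models at $\gamma$ and at $g\gamma$. In this way $G_0\cup\kappa G_0$ acts on the union of the circles $\Pi_\gamma$. The elements of $G_0$ commute with the phases, while $\kappa$ conjugates them.

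Fix one circle $\gamma\in\Lambda_\e$. Its stabilizer $G_\gamma\subset G_0$ acts on $\Pi_\gamma$ by a character. On the scalars, this character has weight $2k-\e\ell_\e$, up to a sign independent of $\e$. The group $G_0$ is generated by $G_\gamma$ and $g_0=\operatorname{diag}(e^{i\pi/k},e^{-i\pi/k})$, and its commutator subgroup is generated by $g_0^2$. This subgroup meets $G_\gamma$ in $\{1\}$ if $k$ is odd, and in $\{\pm1\}$ if $k$ is even. In the second case the weight is even by hypothesis. So the character is trivial on the intersection, and it extends to a character $\chi_\e$ of $G_0$.

The map $\kappa$ acts on $\Pi_\gamma$ as a reflection. Let $\pi_\gamma$ be one of its two fixed points, and put
\[
\pi_{g\gamma}=\chi_\e(g)^{-1}\,g\pi_\gamma,\qquad g\in G_0 .
\]
This is well defined, and $g\pi_{\gamma'}=\chi_\e(g)\pi_{g\gamma'}$ for all $\gamma'\in\Lambda_\e$. We also have $\chi_\e(\kappa g\kappa)=\chi_\e(g)^{-1}$. For $g\in G_\gamma$ this follows by applying $\kappa g\kappa$ to $\pi_\gamma$. For $g=g_0$ it holds because $\kappa g_0\kappa=g_0$ and $\chi_\e(g_0^2)=1$. Therefore $\kappa$ fixes every $\pi_{\gamma'}$.

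Now let $G_1=\{g\in G_0:\chi_+(g)=\chi_-(g)\}$. The character $\chi_+/\chi_-$ has weight $\pm n$ on the scalars. Hence $G_1$ is finite, contains $e^{2\pi i/n}$ and maps onto $D_k$. It is normalized by $\kappa$. For $g\in G_1$, the lift to $L$ multiplied by $\chi_+(g)^{-1}$ respects all the gluing maps. So does the lift of $\kappa$, extended by $\sigma\mapsto-\sigma$. This proves ii).

The characters do not depend on $s$, since they vary in a discrete set, and all the other choices can be made smoothly in $s$. We obtain a $G$-bundle over $S^4\times J$. Such a bundle is pulled back from $S^4$, which gives iii).
\end{proof}

We denote by $\xi^\perp$ the component in $L$ of an $E$-valued form $\xi$. From \eqref{curv} and \eqref{A} we read off
\begin{gather}
|F_A|\leq C(\rho+\ell^{-1})^{-2},\qquad |F_A-F_{A_\gamma}|\leq C\ \text{ on }U_\gamma,\label{pt1}\\
|F_A^\perp|\leq C\rho^{-2}e^{-\ell\rho/2},\qquad |(A-a)(T)|+|u|\leq C/\rho .\label{pt2}
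\end{gather}
Moreover $A-a$ is $O(e^{-\sqrt\ell/2})$ in $C^2$ on $\{\rho\geq\ell^{-1/2}\}$.

\begin{lemma}\label{approx}
The bundle $E$ has $c_2=kj$, and $\YM(A)=32\pi^2k\ell+O(1)$. For all $\alpha\in\Omega^1(E)$,
\begin{equation}\label{error}
|(F_A,d_A\alpha)|\leq C\ell^{-3/4}\|\alpha\| .
\end{equation}
\end{lemma}

\begin{proof}
The energy is given by \eqref{tubeenergy} and \eqref{pt1}, because $\rho^{-2}$ is integrable.

By \eqref{tubeenergy} and the transgression formula, the integral of $\la F_A\wedge F_A\ra$ over $\{\rho_\gamma\leq2r\}$ equals
\[
16\pi^2\e\,(m_\e-\coth2r)+\int_{\{\rho_\gamma=2r\}}b_\gamma\wedge(2f_\gamma+db_\gamma)+o(1).
\]
Let $\iota$ be the inversion $x\mapsto\sqrt s\,x/|x|^2$ followed by $\operatorname{diag}(e^{i\pi/2k},e^{-i\pi/2k})$. It reverses the orientation and exchanges the two families. It preserves $\rho$ and $d\theta$, and it changes the sign of $\omega$. Hence $\iota^*f_{\iota\gamma}=-f_\gamma$ and $\iota^*b_{\iota\gamma}=-b_\gamma$. So the boundary terms cancel in pairs, and $\int_{M_0}f\wedge f=0$. We find $c_2=k(m_--m_+)+o(1)=kj+o(1)$, and both $c_2$ and $kj$ are integers.

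To prove \eqref{error}, let $\alpha_\gamma=\eta(\sqrt\ell\rho_\gamma)\alpha$. By \eqref{hardy} we have $\|\alpha_\gamma\|\leq C\|\alpha\|$. The support of $\alpha_\gamma$ has volume at most $C\ell^{-3/2}$, and on it $|A-A_\gamma|\leq C\rho$. Since $A_\gamma$ solves \eqref{YM}, we deduce from \eqref{pt1} that
\[
|(F_A,d_A\alpha_\gamma)|\leq C\int\big(|\nabla_A\alpha_\gamma|+|\alpha_\gamma|/\rho\big)dv\leq C\ell^{-3/4}\|\alpha\| .
\]
The remainder $\alpha-\sum\alpha_\gamma$ is supported in $\{\rho\geq\ell^{-1/2}\}$. There $d_A^*F_A=O(e^{-\sqrt\ell/4})$, because $f$ is closed and coclosed.
\end{proof}

The next lemma contains the main effect of the finite symmetry.

\begin{lemma}\label{massive}
Every $G$-invariant section $\xi$ of $E$ or of $T^*S^4\otimes E$ satisfies
\begin{equation}\label{perp}
\|\xi^\perp\|_2\leq C\ell^{-1}\|\xi\| .
\end{equation}
Every $G$-invariant section $\xi$ of $E$ also satisfies $\|\xi\|\leq C\|d_A\xi\|_2$.
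\end{lemma}

\begin{proof}
Consider the lift of the Hopf action to $(L,a)$ which agrees with the local lifts near $\Lambda_+$. Its Higgs field is $(\ell_+-u)\sigma$, and $e^{2\pi i/n}\in G$ acts through it. Along each orbit, the invariant section $\xi^\perp$ therefore contains only frequencies in $n\Z$. The distance from $\ell_+$ to $n\Z$ is $\min\{\ell_+,\ell_-\}$, so
\[
\min\{\ell_+,\ell_-\}\,\|\xi^\perp\|_2\leq\|(\mathcal L+i\ell_+)\xi^\perp\|_2 .
\]
By \eqref{pt2}, $(\mathcal L+i\ell_+)\xi^\perp$ differs from $(\nabla_{A,T}\xi)^\perp$ by $O(|\xi|/\rho)$. For one-forms, this error includes the bounded difference between the Lie derivative and the Levi-Civita derivative. Now \eqref{perp} follows from \eqref{hardy}.

If $\xi$ is an invariant section of $E$, the function $\sigma\cdot\xi$ is odd under $\kappa$. So it has mean zero on the connected set $M_0$, where its differential is $\sigma\cdot d_A\xi$. The Poincar\'e inequality and \eqref{perp} give
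\[
\|\xi\|_{L^2(M_0)}\leq C\|d_A\xi\|_2+C\ell^{-1}\|\xi\| .
\]
The Poincar\'e inequality for $|\xi|$ on $S^4$ gives $\|\xi\|_2\leq C(\|\xi\|_{L^2(M_0)}+\|d_A\xi\|_2)$. We conclude by absorbing the term $\ell^{-1}\|\xi\|$.
\end{proof}

Let $\psi$ be a smooth function of $|x|$, equal to $1$ for $|x|^2\leq t_1$ and to $0$ for $|x|^2\geq t_2$. We introduce the $G$-invariant objects
\[
X_-=\psi D,\quad X_+=(1-\psi)D,\quad Y_\pm=i_{X_\pm}F_A,\quad
Z_\pm=\sum_{\gamma\in\Lambda_\pm}\eta(\ell\rho_\gamma/K)\,i_DF_A .
\]
For $\lambda\in\R^2$ we write $Z_\lambda=\lambda_+Z_++\lambda_-Z_-$, and similarly $X_\lambda$ and $Y_\lambda$. The forms $Z_\pm$ have disjoint supports. By \eqref{tubeenergy} and \eqref{pt1}, we have $\|Z_\pm\|_2^2\geq c\ell$ and $\|Y_\pm-Z_\pm\|_2^2\leq C\ell/K$, with $c,C>0$ independent of $K\geq1$. We fix $K$ once and for all so that
\begin{equation}\label{Z}
\|Z_\lambda\|_2^2\geq c\ell|\lambda|^2,\qquad \|Y_\lambda-Z_\lambda\|_2\leq\tfrac1{10}\|Z_\lambda\|_2 .
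\end{equation}
Let $\mathcal H$ be the space of $G$-invariant $E$-valued one-forms $\alpha$ of class $H^1$ such that $(\alpha,Z_+)=(\alpha,Z_-)=0$.

\begin{lemma}\label{coercive}
There is $c>0$ such that $Q(\alpha)\geq c\|\alpha\|^2$ for all $\alpha\in\mathcal H$.
\end{lemma}

\begin{proof}
Otherwise there are a sequence $\ell\to\infty$, parameters $s\in J$ and forms $\alpha_\ell\in\mathcal H$ with $\|\alpha_\ell\|=1$ and $\limsup Q(\alpha_\ell)\leq0$.

In $q(\alpha)$, the component of $F_A$ along $\sigma$ is paired only with $\alpha_\mu^\perp\times\alpha_\nu^\perp$. Hence \eqref{pt1}, \eqref{pt2}, \eqref{perp} and \eqref{hardy} give, for $R\geq1$,
\begin{equation}\label{tail}
\int_{\{\rho\geq R/\ell\}}|q(\alpha_\ell)|\,dv\leq C\big(R^{-2}+e^{-R/2}\big).
\end{equation}

Next we blow up at a circle $\gamma$. Let $O_\theta$ be the rotation about $e_3$ by the angle $\theta$. On $U_\gamma$ we use the coordinates
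\[
\tau=\tfrac n2\,\theta,\qquad \mathbf x=\tfrac n2\,\rho\,O_{-\theta}\,\sigma\in\R^3,
\]
and we rotate the fibres of $E$ by $O_{-\theta}$. The Hopf action and its lift then become translations in $\tau$. So $G$-invariant forms are $\pi$-periodic in $\tau$, and the tube consists of $n$ periods. The round metric, multiplied by a suitable constant, converges smoothly on compact sets to the flat metric of $N=(\R/\pi\Z)\times\R^3$. Since $2m/n\to1$, the connection $A$ converges in the same sense to the monopole $A_\infty$ of the Appendix.

The integrals of $|\nabla_A\alpha|^2$, of $|\alpha|^2/\rho^2$ and of $q(\alpha)$ are scale invariant in dimension four. Therefore, along a subsequence, the one-forms $\sqrt n\,\alpha_\ell$ converge weakly in $H^1_{\rm loc}(N)$ and strongly in $L^2_{\rm loc}(N)$. The limit $\beta_\gamma$ satisfies $\nabla\beta_\gamma\in L^2$ and $\beta_\gamma/|\mathbf x|\in L^2$. By \eqref{tail},
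\begin{equation}\label{qlim}
\int_{S^4}q(\alpha_\ell)\,dv\to\sum_\gamma\int_Nq(\beta_\gamma).
\end{equation}
Lower semicontinuity now yields $\sum_\gamma Q_\infty(\beta_\gamma)\leq0$. By Lemma \ref{bps}, $\beta_\gamma=i_vF_{A_\infty}$ for a constant vector $v$.

The group $G_1$ contains an element over the half-turn about $y(\gamma)$. It acts on $N$ by a translation in $\tau$ and by $\mathbf x\mapsto(-\mathbf x_1,-\mathbf x_2,\mathbf x_3)$. The map $\kappa$ reverses $\tau$ and reflects $\mathbf x$ in a plane containing $e_3$. The limit $\beta_\gamma$ inherits both symmetries, so $v$ is a multiple of $\partial_3$.

As $G$ is transitive on each family, the constraints defining $\mathcal H$ hold on each tube separately. Since $\frac2nD\to\partial_3$, they become
\[
\int_N\eta(|\mathbf x|/K)\,\la\beta_\gamma,i_{\partial_3}F_{A_\infty}\ra=0 .
\]
Thus every $\beta_\gamma$ vanishes. By \eqref{Q} and \eqref{qlim} we get $\liminf Q(\alpha_\ell)\geq1$, a contradiction.
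\end{proof}

We can now solve the equation up to two Lagrange multipliers.

\begin{lemma}\label{reduction}
For each $s\in J$ there are a smooth form $\alpha\in\mathcal H$ and $\lambda\in\R^2$ such that $B=A+\alpha$ satisfies
\begin{equation}\label{EL}
d_B^*F_B+d_Ad_A^*\alpha=Z_\lambda,\qquad \|\alpha\|+\|F_B-F_A\|_2\leq C\ell^{-3/4}.
\end{equation}
For fixed $\ell$, the form $\alpha$ depends continuously on $s$ in $H^1$.
\end{lemma}

\begin{proof}
Consider on $\mathcal H$ the functional
\[
\mathcal E(\alpha)=\YM(A+\alpha)+\|d_A^*\alpha\|_2^2=\YM(A)+2(F_A,d_A\alpha)+Q(\alpha)+\mathcal R(\alpha),
\]
where $\mathcal R(\alpha)=2(d_A\alpha,\alpha\wedge\alpha)+\|\alpha\wedge\alpha\|_2^2$. By \eqref{hardy}, the second derivative of $\mathcal R$ has norm at most $C(\|\alpha\|+\|\alpha\|^2)$. By Lemma \ref{coercive}, $\mathcal E$ is then uniformly convex on a closed ball about $0$ whose radius does not depend on $\ell$ or $s$. Let $\alpha$ be its unique minimizer on this ball.

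The inequality $\mathcal E(\alpha)\leq\mathcal E(0)$ and \eqref{error} give $\|\alpha\|\leq C\ell^{-3/4}$. So $\alpha$ is an interior point, and the estimate in \eqref{EL} follows from \eqref{hardy}. Continuity in $s$ follows from uniqueness and the implicit function theorem.

The Lagrange multiplier rule gives the equation in \eqref{EL} when it is tested against invariant forms. Both sides are invariant, so averaging over $G$ gives it for all test forms; this is symmetric criticality \cite{Pa}. The equation has the form
\[
\nabla_A^*\nabla_A\alpha=\alpha*\nabla_A\alpha+\alpha*\alpha*\alpha+h_1*\alpha+h_2,
\]
where $h_1,h_2$ are smooth and $*$ denotes pointwise bilinear operations. On small balls $\alpha$ is small in $L^4$. The linear $L^p$ theory therefore gives $\alpha\in W^{1,p}$ for $2<p<4$, and bootstrapping shows that $\alpha$ is smooth.
\end{proof}

The multipliers are governed by a single Pohozaev-type quantity,
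\[
\mathcal P(B)=(F_B,\,d_B\,i_{X_-}F_B).
\]
We compute it in the conformal metric $dt^2+g_{S^3}$, where $t=\log|x|$ and $D=\partial_t$. Write $F_B=dt\wedge\mathsf E+\mathsf H$ with $\mathsf E,\mathsf H$ tangential. The Bianchi identity gives $\la F_B,d_Bi_DF_B\ra=\frac12\partial_t|F_B|^2$. Integrating by parts, we obtain for every smooth connection $B$
\begin{equation}\label{poh}
\mathcal P(B)=\frac12\int_{\R\times S^3}\partial_t\psi\,\big(|\mathsf E|^2-|\mathsf H|^2\big),\qquad (F_B,d_B\,i_DF_B)=0 .
\end{equation}

\begin{lemma}\label{multipliers}
Let $B$ be given by Lemma \ref{reduction}. If $\mathcal P(B)=0$, then $B$ solves \eqref{YM}.
\end{lemma}

\begin{proof}
The section $\zeta=d_A^*\alpha$ is invariant, so $\|\zeta\|\leq C\|d_A\zeta\|_2$ by Lemma \ref{massive}. Let $X_\lambda^\flat$ be the one-form dual to $X_\lambda$. Then
\[
(Y_\lambda,d_A\zeta)=(F_A,X_\lambda^\flat\wedge d_A\zeta)=(F_A,\zeta\,dX_\lambda^\flat)-(F_A,d_A(\zeta X_\lambda^\flat)).
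\]
The first term on the right is bounded by $C|\lambda|\,\|\rho^{-1}\|_2\|\zeta/\rho\|_2$, and the second is controlled by \eqref{error}. Hence $|(Y_\lambda,d_A\zeta)|\leq C|\lambda|\,\|d_A\zeta\|_2$. With \eqref{Z} this gives
\[
|(Z_\lambda,d_A\zeta)|\leq\big(\tfrac1{10}+o(1)\big)\|Z_\lambda\|_2\,\|d_A\zeta\|_2 .
\]
The identity $d_B^*d_B^*F_B=0$ and \eqref{EL} imply
\[
(Z_\lambda-d_A\zeta,\ d_A\zeta+\alpha\times\zeta)=0 .
\]
Since $\|\alpha\times\zeta\|_2\leq\|\alpha\|_4\|\zeta\|_4=o(1)\|d_A\zeta\|_2$, we conclude that
\begin{equation}\label{zeta}
\|d_A\zeta\|_2\leq\tfrac15\|Z_\lambda\|_2 .
\end{equation}

By the hypothesis and \eqref{poh}, the form $d_B^*F_B=Z_\lambda-d_A\zeta$ is orthogonal to $i_{X_\lambda}F_B$. By \eqref{Z} and \eqref{EL}, we have $\|i_{X_\lambda}F_B-Z_\lambda\|_2\leq\frac15\|Z_\lambda\|_2$. Therefore
\[
0=(Z_\lambda-d_A\zeta,\ i_{X_\lambda}F_B)\geq\big(1-\tfrac15-\tfrac15-\tfrac1{25}\big)\|Z_\lambda\|_2^2 .
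\]
So $Z_\lambda=0$, and then $d_A\zeta=0$ by \eqref{zeta}.
\end{proof}

\begin{lemma}\label{force}
There is a constant $c_0\neq0$, independent of $\ell$ and $s$, such that the connection $B$ of Lemma \ref{reduction} satisfies
\[
\mathcal P(B)=c_0\,sV'(s)+O(\ell^{-3/4}).
\]
\end{lemma}

\begin{proof}
On the support of $d\psi$ the curvature $F_A=f\sigma$ is bounded. So $\mathcal P(B)=\mathcal P(A)+O(\ell^{-3/4})$ by \eqref{poh} and \eqref{EL}.

Let $\mathsf H_\pm$ be the tangential parts of $f_\pm$. These two forms have opposite duality, so for the connection $A$ we have $|\mathsf E|^2-|\mathsf H|^2=-4\la\mathsf H_+,\mathsf H_-\ra$. The integral of this function over a sphere $\{t\}\times S^3$ in the shell is, up to a fixed sign,
\[
4\int_{\{t\}\times S^3}i_Df_+\wedge f_- .
\]
Inside this sphere $f_+$ is smooth. The form $d\,i_Df_+$ is the Lie derivative of $f_+$ along a conformal field, so it is self-dual and its wedge product with $f_-$ vanishes. Thus $i_Df_+\wedge f_-$ is closed away from $\Lambda_-$.

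By Stokes' theorem we can replace the sphere by the boundaries of shrinking tubes around $\Lambda_-$. On these, $f_-$ restricts to $-\omega$ plus a bounded form. Hence, again with a fixed sign,
\[
\int_{\{t\}\times S^3}i_Df_+\wedge f_-=\pm4\pi\sum_{\gamma\in\Lambda_-}\oint_\gamma i_Df_+ .
\]
By \eqref{u}, $i_Tf_+$ is the differential of $\sum_{\gamma'\in\Lambda_+}2/|y-y(\gamma')|$. Along the ray through $y(\gamma)$ this function equals $2V(|y|)$, and $D|y|=2|y|$. We obtain
\[
\oint_\gamma i_Df_+=2\pi f_+(D,T)=-8\pi sV'(s).
\]
Since $\int\partial_t\psi\,dt=-1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For large $\ell$, the continuous function $s\mapsto\mathcal P(B)$ changes sign on $J$, by Lemma \ref{force} and \eqref{sign}. Let $s(\ell)$ be one of its zeros, and let $B_\ell$ be the corresponding connection. It solves \eqref{YM} by Lemma \ref{multipliers}. Moreover $V'(s(\ell))\to0$, so $s(\ell)\to s_k$.

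The value of $c_2$ and statement i) follow from Lemma \ref{approx} and \eqref{EL}. Statement ii) follows from \eqref{tubeenergy}, \eqref{pt1} and \eqref{EL}, because the energy density of $A_\gamma$ does not depend on $\theta$. By i), $B_\ell$ is not an instanton. Finally, the holonomy group of $B_\ell$ is connected. If it were a proper subgroup it would be abelian, and the curvature would be a non-zero harmonic two-form on $S^4$. Hence $B_\ell$ is irreducible.
\end{proof}

\section{Absence of continuous symmetries}

In this section $B=B_\ell=A+\alpha$ and $s=s(\ell)$. The concentration of the energy leaves only one candidate for a continuous symmetry.

\begin{lemma}\label{candidate}
The group $\Sym(B)$ is compact. For large $\ell$, its Lie algebra is contained in $\R T$.
\end{lemma}

\begin{proof}
The group is closed. Indeed, gauge equivalences are parallel, so they subconverge when the conformal maps converge. It also preserves the non-atomic measure $|F_B|^2dv$, whereas a divergent sequence of conformal maps would concentrate this measure at a point. Hence it is compact.

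Suppose that, for a sequence $\ell\to\infty$, its Lie algebra contains a vector $X_\ell$ of norm one. Let $X$ be a limit of these vectors. By Theorem \ref{thm1} ii), the flow of $X$ preserves the limit measure, and therefore each circle of $\Lambda(s_k)$. Each of the two families lies on exactly one round three-sphere, since two linked circles cannot lie on a two-sphere. So the flow preserves two concentric spheres, and $X$ is a skew-symmetric real linear map of $\C^2$.

This map preserves at least three distinct complex lines, and on each of them it is multiplication by an imaginary number. Decomposing a vector of the third line along the first two, we see that these numbers coincide. Thus $X\in\R T$.

It follows that, for large $\ell$, the Lie algebra is either zero or a line close to $\R T$. Such a line is preserved by $G_1$, which acts isometrically on the conformal algebra and fixes $T$. So $G_1$ fixes $X_\ell$. A conformal field which commutes with $e^{2\pi i/n}$, $n\geq3$, belongs to $\mathfrak u(2)\oplus\R D$. The group $D_k$ fixes no non-zero vector of $\mathfrak{su}(2)$, so $X_\ell\in\R T\oplus\R D$. By compactness its component along $D$ vanishes.
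\end{proof}

\begin{lemma}\label{nohopf}
For large $\ell$ there is no section $\Psi$ of $E$ with $d_B\Psi=-i_TF_B$.
\end{lemma}

\begin{proof}
For $\e=\pm1$, let $\Omega_\e$ be the union of $M_0$ and of the tubes around $\Lambda_\e$. We first show that every section $\xi$ of $E$ over $\Omega_\e$ satisfies
\begin{equation}\label{capacity}
\|\xi\|_{L^4(\Omega_\e)}\leq C\sqrt\ell\,\|d_A\xi\|_{L^2(\Omega_\e)} .
\end{equation}
All norms below are taken over $\Omega_\e$. Let $\mu$ be the mean value of $|\xi|$. The inequalities of Kato, Poincar\'e, Sobolev and Hardy give
\[
\big\||\xi|-\mu\big\|_4+\big\|(|\xi|-\mu)/\rho\big\|_2\leq C\|d_A\xi\|_2 .
\]
Take $\gamma\in\Lambda_\e$ and consider the core $\mathcal C=\{\rho_\gamma\leq1/m\}$, where $A=A_\gamma$. On each slice $\theta=\text{const}$, the rescaled connection converges to the monopole $A_\infty$ on the unit ball of $\R^3$. The latter has no non-zero parallel section, because the values of its curvature span $\R^3$. By Rellich's theorem,
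\[
\ell^2\int_{\mathcal C}|\xi|^2dv\leq C\|d_A\xi\|_2^2 .
\]
The last two estimates imply $\ell^2\mu^2\operatorname{vol}(\mathcal C)\leq C\|d_A\xi\|_2^2$. Since $\operatorname{vol}(\mathcal C)\geq c\ell^{-3}$, we get $\mu\leq C\sqrt\ell\,\|d_A\xi\|_2$, and \eqref{capacity} follows.

By \eqref{localhiggs}, the Higgs fields $e_3+A(T)$ on the tubes around $\Lambda_\e$ extend to a section $\Psi_\e$ over $\Omega_\e$ such that
\[
d_A\Psi_\e=-i_TF_A,\qquad|\Psi_\e|\leq C\ell,\qquad\Psi_\e=(\e\ell_\e-u)\sigma\ \text{ on }M_0 .
\]
Suppose that $\Psi$ exists, and put $\xi_\e=\Psi-\Psi_\e$. Then
\[
d_A\xi_\e=-i_T(F_B-F_A)-\alpha\times\Psi_\e-\alpha\times\xi_\e .
\]
By \eqref{EL} and \eqref{capacity},
\[
\|d_A\xi_\e\|_2\leq C\ell^{1/4}+C\ell^{-1/4}\|d_A\xi_\e\|_2 .
\]
We absorb the last term and apply \eqref{capacity} once more. This gives $\|\xi_\e\|_4\leq C\ell^{3/4}$ for both signs. On $M_0$, however,
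\[
\xi_--\xi_+=\Psi_+-\Psi_-=n\,\sigma,\qquad n=2\ell+j .
\]
This is impossible for large $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that the Hopf circle is contained in $\Sym(B)$. The automorphisms of $(E,B)$ which cover it form a closed group of isometries of the frame bundle of $E$, endowed with its connection metric. This compact Lie group maps onto the circle. So the flow of $T$ has a lift which preserves $B$, and its Higgs field satisfies \eqref{higgs}. This contradicts Lemma \ref{nohopf}. By Lemma \ref{candidate}, $\Sym(B)$ is then compact and discrete, hence finite.

Now let $c_2\notin\{\pm1,\pm2,\pm4\}$. If $c_2$ is a multiple of an odd number $k\geq3$, which includes the case $c_2=0$, we apply Theorem \ref{thm1} with this $k$ and $j=c_2/k$. Otherwise $c_2$ is a multiple of $8$, and we take $k=4$ and the even number $j=c_2/4$. In both cases the energies of the connections $B_\ell$ tend to infinity.
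\end{proof}

\begin{remark}
The six excluded Chern numbers come from the arithmetic of the two polygons, and we make no claim about them. The group $\Sym(B_\ell)$ contains $G$, which has order $4kn$. Our method does not decide whether a non-minimal solution can have a trivial symmetry group.
\end{remark}

\appendix
\section{Appendix}

Here we treat the limit problem of Lemma \ref{coercive}. On $N=(\R/\pi\Z)\times\R^3$, with $t=|\mathbf x|$ and $\sigma=\mathbf x/t$, the Prasad--Sommerfield monopole is the connection
\[
A_\infty=\Big(\frac t{\sinh t}-1\Big)\sigma\times d\sigma+\e\varphi\,\sigma\,d\tau,\qquad\varphi(t)=\coth t-\frac1t .
\]
In this appendix we orient $N$ so that its curvature $F$ is self-dual. We write $\mathcal D\alpha=\big((d_{A_\infty}\alpha)^-,\,d_{A_\infty}^*\alpha\big)$. On forms independent of $\tau$, the equation $\mathcal D\alpha=0$ is the linearized Bogomolny equation together with the usual gauge condition. We use the following known result, in the case of charge one.

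\begin{theorem}[\cite{T2,AH}]\label{four}
The solutions of $\mathcal D\alpha=0$ which are independent of $\tau$ and square integrable on $\R^3$ form a real vector space of dimension four.
\end{theorem}

The forms $i_vF$, with $v\in\R^4$ constant, are such solutions, and $i_vF\neq0$ for $v\neq0$. So there are no others.

\begin{lemma}\label{bps}
Let $\beta$ be an $\R^3$-valued one-form on $N$ such that $\nabla_{A_\infty}\beta$ and $\beta/(1+t)$ belong to $L^2$. Then
\[
Q_\infty(\beta):=\int_N\big(|\nabla_{A_\infty}\beta|^2+q(\beta)\big)\geq0,
\]
and equality implies $\beta=i_vF$ for a constant vector $v$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_0+\beta_1$, where $\beta_0$ is the average of $\beta$ in $\tau$. The connection is independent of $\tau$, so $Q_\infty(\beta)=Q_\infty(\beta_0)+Q_\infty(\beta_1)$.

The frequencies of $\beta_1$ are non-zero even integers. Hence on each circle
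\[
\int|\nabla_\tau\beta_1|^2d\tau\geq(2-\varphi)^2\int|\beta_1|^2d\tau .
\]
In an orthonormal frame containing $\partial_\tau$ and $\partial_t$, the six components of $F$ form three dual pairs, of norms $\varphi'$, $\varphi/\sinh t$ and $\varphi/\sinh t$. So \eqref{Q} gives
\[
|q(\beta_1)|\leq\Big(2\varphi'+\frac{4\varphi}{\sinh t}\Big)|\beta_1|^2 .
\]
We claim that this coefficient is smaller than $(2-\varphi)^2$ everywhere. We have $0<\varphi'\leq\min\{1/3,t^{-2}\}$ and $\varphi\leq\min\{1,t/3\}$.

For $t\leq2$, the coefficient is at most $2$. On the other hand $\varphi<0.54$, so $(2-\varphi)^2>2.1$.

For $t\geq2$ we have $t/\sinh t<0.56$, so the coefficient is at most $3.24/t$. On the other hand $\varphi<1.04-1/t$, so
\[
(2-\varphi)^2>0.92+1.92/t>3.24/t .
\]
Thus $Q_\infty(\beta_1)\geq0$, with equality only if $\beta_1=0$.

For compactly supported forms, the self-duality of $F$ gives
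\[
Q_\infty(\alpha)=2\|(d_{A_\infty}\alpha)^-\|_2^2+\|d_{A_\infty}^*\alpha\|_2^2 .
\]
Since $|F|\leq C(1+t)^{-2}$, this identity extends to $\beta_0$ by cutting off. Hence $Q_\infty(\beta_0)\geq0$, and equality means $\mathcal D\beta_0=0$.

It remains to check that in this case $\beta_0\in L^2$. We have $\nabla_\tau\beta_0=\e\varphi\,\sigma\times\beta_0$, so the part of $\beta_0$ orthogonal to $\sigma$ is in $L^2$. Let $b=(1-\eta(t))\,\sigma\cdot\beta_0$, which belongs to $\dot H^1(\R^3;\R^4)$. Let $\mathcal D_0$ be the analogue of $\mathcal D$ for real-valued forms. Since $\nabla_{A_\infty}\sigma$ decays exponentially,
\[
|\mathcal D_0b|\leq Ce^{-t/2}|\beta_0| ,
\]
and so $\mathcal D_0b\in L^1\cap L^2(\R^3)$. The operator $\mathcal D_0$ has constant coefficients and is elliptic. Therefore the Fourier transform of $b$ satisfies $|\hat b(\xi)|\leq C|\xi|^{-1}|\widehat{\mathcal D_0b}(\xi)|$. The function $|\xi|^{-1}$ is locally square integrable in $\R^3$, so $b\in L^2$. Theorem \ref{four} now completes the proof.
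\end{proof}

\end{document}
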